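\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\n{{\mathbf n}}
\def\B{{\mathcal B}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Stochastic harmonic chains with random masses]{A fractional diffusion equation derived from stochastic harmonic chains with random masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an infinite chain of harmonic oscillators with i.i.d.\ masses, in which neighbouring particles undergo random collisions that conserve energy and momentum. For every collision rate $\gamma>0$ and almost every realization of the masses, we show that the thermal energy follows a fractional diffusion equation with exponent $\frac34$. The coefficient is deterministic and is expressed through an explicit Jacobi matrix. It is of order $\gamma$ as $\gamma\to0$, whereas for equal masses it is of order $\gamma^{-1/2}$. The disorder survives in the limit because the localization length and the mean free path of long waves are of the same order.
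\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background : Equal mass model}

One-dimensional chains that conserve momentum are expected to violate Fourier's law. A standard model in which this can be proved is the harmonic chain whose neighbouring particles exchange their velocities at rate $\gamma$. For noises of this type, the divergence of the Green--Kubo conductivity was shown in \cite{BBO}. The equation
\begin{equation}\label{fde}
\partial_tW(y,t)=-D(-\Delta)^{\frac34}W(y,t)
\end{equation}
for the thermal energy was obtained through a phonon Boltzmann equation in \cite{BOS,KJO}, and directly from the dynamics in \cite{JKO}; see \cite{BGJ} for a related model. Suda \cite{Su} treated interactions that decay like $|x|^{-\theta}$ and found the exponent $\frac3{7-\theta}$ for $2<\theta\le3$. Recently, Komorowski and Olla \cite{KO} derived the limit for a finite chain between heat baths. For velocity exchanges and unit masses the coefficient is $D=(8\gamma)^{-1/2}$.

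The direct limits of \cite{JKO,Su} rest on the following idea, which has a kinetic counterpart in \cite{MMM}. After a Laplace transform in time, the second moments are expressed through the part of the energy that is seen by the noise. This quantity solves a scalar equation, whose multiplier is dominated by the long waves. The computation is carried out in Fourier variables, so it requires a translation invariant chain.

\subsection{Random mass model}

If the masses are independent with mean $1$ and variance $\sigma^2>0$, the normal modes of the harmonic chain are localized. The localization length at a small frequency $\omega$ is of order $(\sigma\omega)^{-2}$ \cite{MI,AH}. Without noise the temperature profile does not move on any time scale \cite{BHO}. It is therefore natural to ask whether disorder restores Fourier's law when a momentum conserving interaction between the modes is present. For anharmonic chains this question has been debated on the basis of simulations \cite{LZH,DS}.

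The rigorous results on disordered chains with noise that we know of concern noises that destroy momentum conservation. In that case the conductivity is finite \cite{B,BH}, and the equilibrium energy fluctuations, averaged over the masses, are diffusive \cite{ES}. We know of no scaling limit for the energy when the masses are random and the noise conserves momentum.

Here we answer the question for the harmonic chain with elastic collisions, which reduce to velocity exchanges when the masses are equal. Theorem \ref{main0} states that \eqref{fde} holds for almost every realization of the masses, both out of equilibrium and for equilibrium correlations. Neither the disorder nor the noise is assumed to be small. The coefficient is given by \eqref{defD}, and Theorem \ref{main2} shows that
\[
\frac{\nu}{\sqrt8\,(\nu+\sigma^2/4)^{3/2}}\le D\le\frac{\nu}{\sqrt8\,(\nu+\sigma^2/16)^{3/2}},\qquad \nu:=2\gamma\,\E\Big[\frac{m_0m_1}{m_0+m_1}\Big].
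\]
Thus the disorder leaves the exponent unchanged, but it reverses the dependence of $D$ on a weak noise.

\begin{center}
\begin{tabular}{|c||c|c|c|}\hline
Model & Masses & Noise & Thermal energy\\ \hline\hline
\cite{JKO} & equal & momentum conserving & exponent $3/4$\\ \hline
\cite{Su}, $2<\theta\le3$ & equal & momentum conserving & exponent $3/(7-\theta)$\\ \hline
\cite{BHO} & random & none & frozen\\ \hline
\cite{B,ES} & random & not conserving & diffusive\\ \hline
This paper & random & momentum conserving & exponent $3/4$\\ \hline
\end{tabular}
\end{center}

We carry out the reduction of \cite{JKO,Su} in position space. The scalar quantity is now attached to the relative velocity of a colliding pair, and the multiplier becomes the generator of a random walk with long jumps. Closed equations of this kind were used for self-consistent reservoirs in \cite{BLL} and for velocity flips in \cite{Lu}. A jump of length $L$ is carried by waves of frequency $\omega\sim L^{-1/2}$. Their mean free path $(\nu\omega^2)^{-1}$ and their localization length are both of order $L$, so neither effect is a perturbation of the other.

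To compute the jump law we use the moment recursions of Berezinskii \cite{Be}. The corresponding equations for absorbing layered media are classical \cite{KP,BK}, and so is the principle that decorrelation in frequency produces self-averaging \cite{FGPS}. We prove the quantitative two-frequency version that is needed for an almost sure limit. The homogenization of the walk needs no corrector, as for the stable-like forms of \cite{KPZ,CCKW}.

Section 2 fixes the notation and Section 3 defines the model. The results are stated in Section 4 and proved in Sections 5, 6 and 7. Two elementary lemmas are collected in the appendix.

\section{Notations}

The masses $\{m_x;x\in\Z\}$ are i.i.d.\ with values in an interval $[m_-,m_+]\subset(0,\infty)$. We write $\E$ for the expectation over the masses, and ``a.s.'' refers to their law. By a change of units we assume $\E m_0=1$. We put
\[
\sigma^2:=\operatorname{Var}(m_0),\qquad \kappa:=\frac{\sigma^2}4,\qquad \mu_x:=\frac{m_xm_{x+1}}{m_x+m_{x+1}},\qquad \nu:=2\gamma\E\mu_0 .
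\]
A \emph{stationary field} is a family of the form $Y_x=Y((m_{x+y})_{y\in\Z})$. The expectation over the initial condition and the collisions, for fixed masses, is denoted by $\mathbf E$.

We write $f\lesssim g$ or $f=O(g)$ if $|f|\le Cg$. The constant $C$ may depend on $\gamma$, on the law of the masses and on fixed test functions, but not on the realization of the masses. The real Schwartz space is $\mathbb S(\R)$, and $(-\Delta)^{3/4}$ multiplies $e^{ipy}$ by $|p|^{3/2}$. The Hilbert--Schmidt norm is $\|\cdot\|_{\rm HS}$.

\section{The dynamics}

\subsection{Deterministic dynamics}

Let $v_x$ be the velocity of particle $x$ and $r_x$ the stretch of the spring between $x$ and $x+1$. The energy at $x$ is $e_x:=\frac12(r_x^2+m_xv_x^2)$. The configurations $z=(r_x,v_x)_{x\in\Z}$ of finite energy form a Hilbert space $\mathcal H$ with $\|z\|^2=2\sum_xe_x$. Newton's equations read $\dot z=Az$, where
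\[
(Az)_x:=\Big(v_{x+1}-v_x,\ \frac{r_x-r_{x-1}}{m_x}\Big).
\]
The operator $A$ is bounded and antisymmetric. We denote by $\Pi_x$ the orthogonal projection onto the coordinates $(r_x,v_x)$.

\subsection{Elastic collisions and definition of the dynamics}

Each bond $(x,x+1)$ carries an independent Poisson clock of rate $\gamma>0$. When it rings, the two particles collide elastically:
\[
v_x\mapsto v_x+\frac{2\mu_x}{m_x}(v_{x+1}-v_x),\qquad v_{x+1}\mapsto v_{x+1}-\frac{2\mu_x}{m_{x+1}}(v_{x+1}-v_x).
\]
This is the only nontrivial change of the two velocities that conserves momentum and kinetic energy. Let $\n_x\in\mathcal H$ be the unit vector defined by
\[
\langle\n_x,z\rangle=\sqrt{\mu_x}\,(v_{x+1}-v_x),
\]
and let $N_x$ be the orthogonal projection onto $\n_x$. The collision is then the reflection $S_x:=I-2N_x$.

The bonds that have not rung up to time $t$ cut $\Z$ into finite intervals. Hence the time-ordered product $U_t$ of the collisions is a well-defined orthogonal operator. Let $V_t$ be the solution of $\dot V_t=U_t^*AU_tV_t$, $V_0=I$, given by the Dyson series. We define
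\[
z(t):=O_tz(0),\qquad O_t:=U_tV_t .
\]
The operator $O_t$ is orthogonal. Each coordinate of $z(t)$ follows Newton's equation between the collisions that affect it.

In the equilibrium state at temperature $T$, the variables $r_x(0)$ and $\sqrt{m_x}v_x(0)$ are independent centered Gaussians of variance $T$. The coordinates of $O_tz(0)$ are then defined by series converging in mean square, and the process is stationary. Its energy correlation function is
\[
\mathcal S_{x,y}(t):=\mathbf E[(e_x(t)-T)(e_y(0)-T)].
\]

\section{Main Result : Quenched superdiffusion of the energy}

\subsection{The coefficient}

For $n\ge0$ define, with $0^0=1$,
\[
u_n:=\int_0^\infty e^{-t}\Big(\frac{\kappa t}{\kappa t+2\nu}\Big)^ndt,\qquad u_n^\pm:=u_n\pm u_{n+1}.
\]
For $\iota\in\{0,1\}$ and a sequence $(f_n)_{n\ge0}$ put
\begin{equation}\label{defB}
(\B_\iota f)_n:=\kappa(n+\iota)^2(f_n-f_{n+1})+\kappa n^2(f_n-f_{n-1})+\nu(2n+\iota)f_n .
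\end{equation}
On finitely supported sequences, $\B_1$ is symmetric and bounded below by $\nu$. Let $\B$ be its Friedrichs extension in $\ell^2(\Z_{\ge0})$. We set
\begin{equation}\label{defD}
D:=\frac1{\sqrt8}\langle u^-,\B^{-1/2}u^-\rangle\in(0,\infty),\qquad P_t:=e^{-tD(-\Delta)^{3/4}}.
\end{equation}

\subsection{Superdiffusion of the energy : direct limit}

For $0<\epsilon<1$ consider initial laws on $\mathcal H$ with finite mean energy. They may depend on the masses. Let $\mathcal C_\epsilon:=\mathbf E_\epsilon[z(0)\otimes z(0)]$. We assume the thermal type condition
\begin{equation}\label{thermal}
\sup_\epsilon\epsilon\|\mathcal C_\epsilon\|_{\rm HS}^2<\infty,
\end{equation}
as in \cite{KO}, and that there is $W_0\in L^2(\R)$ with
\begin{equation}\label{initial}
\lim_{\epsilon\to0}\epsilon\sum_xJ(\epsilon x)\mathbf E_\epsilon[e_x(0)]=\int_\R JW_0\,dy,\qquad J\in\mathbb S(\R).
\end{equation}
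Both conditions hold for local equilibrium states with a continuous, compactly supported temperature profile $W_0(\epsilon x)$.

\begin{theorem}\label{main0}
Let $\gamma>0$. For almost every realization of the masses the following limits hold for all $J,J'\in\mathbb S(\R)$, uniformly for $t$ in bounded subsets of $[0,\infty)$.

\noindent$(1)$ For every family of initial laws satisfying \eqref{thermal} and \eqref{initial},
\[
\lim_{\epsilon\to0}\epsilon\sum_xJ(\epsilon x)\mathbf E_\epsilon[e_x(\epsilon^{-3/2}t)]=\int_\R J(y)W(y,t)\,dy,
\]
where $W(\cdot,t)=P_tW_0$ is the solution of \eqref{fde} with $D$ given by \eqref{defD}.

\noindent$(2)$ In equilibrium at temperature $T$,
\[
\lim_{\epsilon\to0}\epsilon\sum_{x,y}J(\epsilon x)J'(\epsilon y)\mathcal S_{x,y}(\epsilon^{-3/2}t)=T^2\int_\R J'\,P_tJ\,dy .
\]
\end{theorem}

\begin{remark}
By \eqref{wick} below, $x\mapsto T^{-2}\E\mathcal S_{x,0}(t)$ is a probability distribution on $\Z$. Averaging $(2)$ over the masses shows that, after division of $x$ by $t^{2/3}$, it converges to a symmetric $\frac32$-stable law. In particular the energy diffusivity $t^{-1}\sum_xx^2\E\mathcal S_{x,0}(t)$ diverges, however strong the disorder is.
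\end{remark}

\subsection{Long flights of the energy}

The mean of $z(t)$ evolves with the generator
\[
G:=A-2\gamma\sum_xN_x .
\]
Consider the damped wave $e^{tG}\n_x$ emitted at the bond $x$. The fraction of its energy that is absorbed at the bond $y$ is
\[
K_{xy}:=4\gamma\int_0^\infty\langle\n_y,e^{tG}\n_x\rangle^2dt .
\]
For $L\in\N$ we put $\Gamma_x^\pm(L):=\sum_{y:\,\pm(y-x)\ge L}K_{xy}$. The next result is the main ingredient of Theorem \ref{main0}.

\begin{theorem}\label{main1}
$(1)$ For every sequence of masses in $[m_-,m_+]$ we have $\Gamma_x^\pm(L)\lesssim L^{-3/2}$, uniformly in $x$ and $L$.

\noindent$(2)$ Almost surely, for every $x\in\Z$,
\[
\lim_{L\to\infty}L^{3/2}\Gamma_x^\pm(L)=c_*\mu_x,\qquad c_*:=\frac{D}{\sqrt{8\pi}\,\nu}.
\]
\end{theorem}

\subsection{Effect of the localization on the coefficient}

\begin{theorem}\label{main2}
The coefficient \eqref{defD} satisfies
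\[
\nu\Big(\nu+\frac{\sigma^2}4\Big)^{-3/2}\le\sqrt8\,D\le\nu\Big(\nu+\frac{\sigma^2}{16}\Big)^{-3/2}.
\]
In particular $D=(8\gamma)^{-1/2}$ if $\sigma=0$. If $\sigma>0$, then $D<(8\nu)^{-1/2}$, and $D/\gamma$ stays between two positive constants as $\gamma\to0$.
\end{theorem}

\begin{remark}
Theorem \ref{main2} rules out two natural formal approximations. Replacing the masses and the damping by their averages predicts $(8\nu)^{-1/2}$. Adding backscattering at the Rayleigh rate $\kappa\omega^2$ to the phonon Boltzmann equation predicts $8^{-1/2}\nu(\nu^2+2\kappa\nu)^{-3/4}$, which is of order $\gamma^{1/4}$. The true order $\gamma$ is that of hopping between localized modes, as for the conductivity of the pinned chain in \cite{BH}.
\end{remark}

\section{Proof of Theorem \ref{main0}}

\subsection{Overview of the proof}

We follow the evolution of quadratic observables and show that its resolvent converges to the resolvent of \eqref{fde}. The resolvent is determined by its diagonal elements in the directions $\n_x$, and these solve the closed equation \eqref{closed}. We homogenize that equation with the help of Theorem \ref{main1}, whose proof in Section 6 uses only \eqref{dissip} from the present section. Finally we recover the whole observable from its diagonal elements.

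\subsection{Time evolution of quadratic observables}

For a bounded symmetric operator $Q$ on $\mathcal H$, It\^o's formula gives $\mathbf E[O_t^*QO_t]=e^{t\mathcal L}Q$, where
\begin{equation}\label{generator}
\mathcal LQ:=QA-AQ+\gamma\sum_x(S_xQS_x-Q)=G^*Q+QG+4\gamma\sum_x\langle\n_x,Q\n_x\rangle N_x .
\end{equation}
The families $\{\n_{2x}\}$ and $\{\n_{2x+1}\}$ are orthonormal. Hence $\mathcal L$ is bounded both for the operator norm and for $\|\cdot\|_{\rm HS}$. The semigroup contracts both norms, since $O_t$ is orthogonal.

We equip the symmetric Hilbert--Schmidt operators with the norm $\|Q\|_\epsilon^2:=\frac\epsilon2\Tr Q^2$. For $J\in L^2(\R)$ let
\[
\pi_\epsilon J:=\sum_x\Big(\frac1\epsilon\int_{\epsilon x}^{\epsilon(x+1)}J\,dy\Big)\Pi_x,
\]
so that $\|\pi_\epsilon J\|_\epsilon\le\|J\|_{L^2}$. For $J\in\mathbb S(\R)$ we write $J_x:=J(\epsilon x)$ and $M_J:=\sum_xJ_x\Pi_x$. Then $\|M_J-\pi_\epsilon J\|_\epsilon\to0$.

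\begin{proposition}\label{semigroup}
Almost surely, for all $J\in L^2(\R)$ and $t_0>0$,
\[
\lim_{\epsilon\to0}\sup_{t\le t_0}\big\|e^{\epsilon^{-3/2}t\mathcal L}\pi_\epsilon J-\pi_\epsilon P_tJ\big\|_\epsilon=0 .
\]
\end{proposition}

This proposition implies Theorem \ref{main0}. Indeed, put $\Phi_\epsilon(Q):=\frac\epsilon2\Tr(Q\mathcal C_\epsilon)$. By \eqref{thermal}, $\Phi_\epsilon$ is bounded with respect to $\|\cdot\|_\epsilon$, uniformly in $\epsilon$. By \eqref{initial} and density, $\Phi_\epsilon(\pi_\epsilon J)\to\int JW_0$ uniformly on compact subsets of $L^2(\R)$. The sum in (1) equals $\Phi_\epsilon(e^{\epsilon^{-3/2}t\mathcal L}M_J)$, so (1) follows. In equilibrium, Wick's formula applied conditionally on the clocks gives
\begin{equation}\label{wick}
\mathcal S_{x,y}(t)=\frac{T^2}2\mathbf E\Tr(O_t^*\Pi_xO_t\Pi_y).
\end{equation}
The sum in (2) therefore equals $T^2\frac\epsilon2\Tr\big(M_{J'}\,e^{\epsilon^{-3/2}t\mathcal L}M_J\big)$, and (2) follows.

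To prove the proposition we use the Trotter--Kato theorem for varying spaces \cite[Chapter 1, Theorem 6.1]{EK}. It gives the stated convergence of contraction semigroups provided that, for each $\phi$ in a core of $(-\Delta)^{3/4}$, there are $Q_\epsilon$ with
\[
\|Q_\epsilon-\pi_\epsilon\phi\|_\epsilon\to0,\qquad\|\epsilon^{-3/2}\mathcal LQ_\epsilon+\pi_\epsilon D(-\Delta)^{3/4}\phi\|_\epsilon\to0 .
\]
As a core we take the real functions whose Fourier transform lies in $C_c^\infty(\R\setminus\{0\})$. Fix such a $\phi$ and put
\[
\eta:=\epsilon^{3/2},\qquad\psi:=D(-\Delta)^{3/4}\phi,\qquad J:=\phi+\psi,\qquad Q_\epsilon:=\eta(\eta-\mathcal L)^{-1}M_J .
\]
The functions $\phi,\psi,J$ belong to $\mathbb S(\R)$. Since $\eta^{-1}\mathcal LQ_\epsilon=Q_\epsilon-M_J$, it suffices to prove
\begin{equation}\label{goal}
\lim_{\epsilon\to0}\|Q_\epsilon-M_\phi\|_\epsilon=0 .
\end{equation}
We will apply the ergodic theorem to countably many fields that do not depend on $\phi$. The exceptional set of masses is thus independent of $\phi$.

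\subsection{Laplace transform and the closed equation}

For $\eta\ge0$ define
\begin{gather*}
K^\eta_{xy}:=4\gamma\int_0^\infty e^{-\eta t}\langle\n_y,e^{tG}\n_x\rangle^2dt,\\
H^\eta_{xy}:=\int_0^\infty e^{-\eta t}\|\Pi_ye^{tG}\n_x\|^2dt,\qquad h^\eta_x:=\sum_yH^\eta_{xy}.
\end{gather*}
We omit the superscript when $\eta=0$.

\begin{lemma}\label{kernel}
$(1)$ $K^\eta$ is symmetric, and $\sum_yK^\eta_{xy}=1-\eta h^\eta_x$ for $\eta>0$.

\noindent$(2)$ For $\eta\le1$, $K^\eta_{x,x+1}$ and $h^\eta_x$ are bounded below by a positive constant.

\noindent$(3)$ $\E h_0=\frac1{2\gamma}$, and almost surely $e^{tG}\to0$ strongly as $t\to\infty$.
\end{lemma}

\begin{proof}
The involution $(r,v)\mapsto(-r,v)$ fixes every $\n_x$, commutes with every $\Pi_x$, and conjugates $G$ to $G^*$. We call it time reversal. It gives the symmetry of $K^\eta$. The rest of (1) follows by integrating
\begin{equation}\label{dissip}
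\frac d{dt}\|e^{tG}z\|^2=-4\gamma\sum_y\langle\n_y,e^{tG}z\rangle^2
\end{equation}
against $e^{-\eta t}$. For (2), restrict the integrals to a short time interval and use $\|G\|\lesssim1$ and $|\langle\n_x,\n_{x+1}\rangle|=\sqrt{\mu_x\mu_{x+1}}/m_{x+1}$.

For (3), apply \eqref{dissip} with $G^*$ in place of $G$ to an orthonormal basis of the range of $\Pi_y$. This gives
\begin{equation}\label{column}
4\gamma\sum_xH_{xy}=2-\lim_{t\to\infty}\|e^{tG^*}\Pi_y\|_{\rm HS}^2 .
\end{equation}
By stationarity, $\E h_0=\E\sum_xH_{x0}\le\frac1{2\gamma}$. So almost surely every $h_x$ is finite, and $e^{tG}\n_x\to0$.

The set of $z$ with $e^{tG}z\to0$ is a closed $G$-invariant subspace. It contains the closed span of the $\n_x$, which is $\{r=0\}$. It therefore contains $A\{r=0\}$, which is dense in $\{v=0\}$, and so it equals $\mathcal H$. By time reversal the limit in \eqref{column} vanishes, and $\E h_0=\frac1{2\gamma}$.
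\end{proof}

Put $\theta_x:=\langle\n_x,Q_\epsilon\n_x\rangle$. Then $\theta\in\ell^2(\Z)$ and $|\theta_x|\le\|J\|_\infty$. By \eqref{generator}, the resolvent equation can be written as
\begin{equation}\label{duhamel}
Q_\epsilon=\int_0^\infty e^{-\eta t}e^{tG^*}\Big(\eta M_J+4\gamma\sum_y\theta_yN_y\Big)e^{tG}dt .
\end{equation}
We take the diagonal element at $\n_x$ and use Lemma \ref{kernel} (1). The result is
\begin{equation}\label{closed}
h^\eta_x\theta_x+\frac1\eta\sum_yK^\eta_{xy}(\theta_x-\theta_y)=\sum_yH^\eta_{xy}J_y .
\end{equation}

\subsection{Homogenization of the closed equation}

Let $f_x:=\theta_x-\phi_x$, so that $|f_x|\lesssim1$. Define
\[
\mathcal E(f,g):=\frac\epsilon{2\eta}\sum_{x,y}K^\eta_{xy}(f_x-f_y)(g_x-g_y),\qquad X_\epsilon^2:=\epsilon\sum_xh^\eta_xf_x^2+\mathcal E(f,f).
\]
By Lemma \ref{kernel}, $X_\epsilon$ is finite and
\begin{equation}\label{elliptic}
\epsilon\sum_xf_x^2\lesssim X_\epsilon^2,\qquad\epsilon\sum_x(f_{x+1}-f_x)^2\lesssim\eta X_\epsilon^2 .
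\end{equation}
We call a quantity \emph{negligible} if its ratio to $1+X_\epsilon$ tends to $0$ as $\epsilon\to0$. We also write $\chi_x:=(1+\epsilon^2x^2)^{-1}$.

\begin{lemma}\label{replace}
Let $Y$ be an integrable stationary field. Almost surely, for every $g\in\mathbb S(\R)$,

\noindent$(1)$ $\epsilon\sum_{x,y}H_{xy}|g_x-g_y|\to0$,

\noindent$(2)$ $\epsilon\sum_xf_xg_x(Y_x-\E Y_0)$ is negligible.
\end{lemma}

\begin{proof}
(1) Fix $\ell\in\N$. If $|x-y|\le\ell\le\epsilon^{-1}$, then $|g_x-g_y|\lesssim\epsilon\ell\chi_x$. By Lemma \ref{ergodic} the contribution of these pairs tends to $0$. The other pairs contribute at most
\[
\epsilon\sum_x|g_x|\sum_{|y-x|>\ell}(H_{xy}+H_{yx})\longrightarrow2\|g\|_{L^1}\E\sum_{|y|>\ell}H_{0y}.
\]
The right side tends to $0$ as $\ell\to\infty$.

(2) Since $f$ is bounded, Lemma \ref{ergodic} shows that replacing $Y$ by a truncation $Y'$ costs $O(\E|Y_0-Y'_0|)$ in the limit. So we may assume that $Y$ is bounded. By \eqref{elliptic},
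\[
\epsilon\sum_x|f_{x+1}g_{x+1}-f_xg_x|\lesssim\eta^{1/2}X_\epsilon+\epsilon .
\]
Hence, for fixed $\ell$, the error made in replacing $Y_x$ by $Y^\ell_x:=\ell^{-1}\sum_{j=1}^\ell Y_{x+j}$ is negligible. By Lemma \ref{ergodic} the new sum is $O(\E|Y^\ell_0-\E Y_0|)$ in the limit. This tends to $0$ as $\ell\to\infty$.
\end{proof}

\begin{proposition}\label{homog}
Almost surely, $X_\epsilon\to0$.
\end{proposition}

\begin{proof}
Multiply \eqref{closed} by $\epsilon f_x$ and sum over $x$:
\[
X_\epsilon^2=\epsilon\sum_{x,y}f_xH^\eta_{xy}(J_y-J_x)+\epsilon\sum_xf_xh^\eta_x\psi_x-\mathcal E(\phi,f).
\]
The first term tends to $0$ by Lemma \ref{replace} (1). In the second term, Lemma \ref{ergodic} (2) lets us replace $h^\eta_x$ by $h_x$, and Lemma \ref{replace} (2) lets us replace $h_x$ by its mean. Thus
\begin{equation}\label{energy}
X_\epsilon^2=\frac\epsilon{2\gamma}\sum_xf_x\psi_x-\mathcal E(\phi,f)+\text{negligible terms}.
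\end{equation}

Fix $\ell\in\N$. Split $\mathcal E=\mathcal E_{\rm in}+\mathcal E_{\rm out}$, where $\mathcal E_{\rm in}$ contains the pairs with $\ell^{-1}<\epsilon|x-y|\le\ell$. Theorem \ref{main1} (1) implies $\sum_{|y-x|\le L}(y-x)^2K_{xy}\lesssim L^{1/2}$. Therefore
\[
\mathcal E_{\rm out}(\phi,\phi)\lesssim\frac{\epsilon^2}\eta(\epsilon\ell)^{-1/2}+\frac1\eta\Big(\frac\epsilon\ell\Big)^{3/2}\lesssim\ell^{-1/2},
\]
and the Cauchy--Schwarz inequality gives $|\mathcal E_{\rm out}(\phi,f)|\lesssim\ell^{-1/4}X_\epsilon$.

By the symmetry of $K^\eta$,
\[
\mathcal E_{\rm in}(\phi,f)=\epsilon\sum_xf_x\,\frac1\eta\sum_{y:\,\ell^{-1}<\epsilon|x-y|\le\ell}K^\eta_{xy}(\phi_x-\phi_y).
\]
In this sum $|\phi_x-\phi_y|\le C_\ell\chi_x$. We first replace $K^\eta$ by $K$. We have
\[
0\le\frac{K_{xy}-K^\eta_{xy}}\eta\le K'_{xy}:=4\gamma\int_0^\infty t\langle\n_y,e^{tG}\n_x\rangle^2dt,
\]
and $\sum_yK'_{xy}\le h_x$ by \eqref{dissip}. The error is at most $C_\ell\,\epsilon\sum_x\chi_x\sum_{|y-x|>1/(\epsilon\ell)}K'_{xy}$, which tends to $0$ by Lemma \ref{ergodic} (2).

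Next define the Schwartz function
\[
\Lambda_\ell\phi(y):=\frac32c_*\int_{\ell^{-1}<|y'|\le\ell}\frac{\phi(y)-\phi(y+y')}{|y'|^{5/2}}dy'
\]
and the field $Y^\epsilon_x:=\max_\pm\sup_{L>1/(\epsilon\ell)}|L^{3/2}\Gamma^\pm_x(L)-c_*\mu_x|$. By Theorem \ref{main1}, $Y^\epsilon$ is bounded and decreases to $0$ a.s.\ as $\epsilon\downarrow0$. An integration by parts against the tails of the two jump measures gives
\[
\Big|\frac1\eta\sum_{y:\,\ell^{-1}<\epsilon|x-y|\le\ell}K_{xy}(\phi_x-\phi_y)-\mu_x\Lambda_\ell\phi(\epsilon x)\Big|\le C_\ell(Y^\epsilon_x+\epsilon)\chi_x .
\]
By Lemma \ref{ergodic} (2) and Lemma \ref{replace} (2), we conclude that $\mathcal E_{\rm in}(\phi,f)$ equals $\E[\mu_0]\,\epsilon\sum_xf_x\Lambda_\ell\phi(\epsilon x)$ up to negligible terms.

We insert these estimates in \eqref{energy} and use \eqref{elliptic} and $\nu=2\gamma\E\mu_0$:
\[
\limsup_{\epsilon\to0}\frac{X_\epsilon^2}{1+X_\epsilon}\lesssim\ell^{-1/4}+\|\psi-\nu\Lambda_\ell\phi\|_{L^2}.
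\]
Since $\frac32\int_\R(1-\cos y)|y|^{-5/2}dy=\sqrt{8\pi}$, the function $\nu\Lambda_\ell\phi$ converges in $L^2$ to $\sqrt{8\pi}\,\nu c_*(-\Delta)^{3/4}\phi=\psi$. We let $\ell\to\infty$.
\end{proof}

\subsection{Identification of the limit}

It remains to prove \eqref{goal}. By \eqref{duhamel} we have $Q_\epsilon=\sum_x(\theta_xE_x+J_xE'_x)$, where
\[
E_x:=4\gamma\int_0^\infty e^{-\eta t}e^{tG^*}N_xe^{tG}dt,\qquad E'_x:=\eta\int_0^\infty e^{-\eta t}e^{tG^*}\Pi_xe^{tG}dt .
\]
These operators are nonnegative, and $\sum_x(E_x+E'_x)=I$ by \eqref{dissip}. For any nonnegative operators $T_j$ with sum $I$ and bounded real $c_j$, the Cauchy--Schwarz inequality gives $\|\sum_jc_jT_jz\|^2\le\sum_jc_j^2\langle z,T_jz\rangle$. We apply this to $Q_\epsilon-\phi_yI$ and to an orthonormal basis of the range of $\Pi_y$, and sum over $y$:
\[
\|Q_\epsilon-M_\phi\|^2_{\rm HS}\le\sum_{x,y}\Big\{(\theta_x-\phi_y)^2\Tr(E_x\Pi_y)+(J_x-\phi_y)^2\Tr(E'_x\Pi_y)\Big\}.
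\]
By time reversal, $\Tr(E_x\Pi_y)=4\gamma H^\eta_{xy}$, and $\Tr(E'_x\Pi_y)$ is symmetric in $x,y$ with row sums
\[
\varrho^\eta_x:=\int_0^\infty e^{-t}\|e^{tG/\eta}\Pi_x\|^2_{\rm HS}\,dt .
\]
By Lemma \ref{kernel} (3), $\varrho^\eta_x$ decreases to $0$ as $\eta\downarrow0$. We obtain
\[
\|Q_\epsilon-M_\phi\|_\epsilon^2\lesssim X_\epsilon^2+\epsilon\sum_{x,y}H_{xy}|\phi_x-\phi_y|+\epsilon\sum_x\varrho^\eta_x\chi_x .
\]
The three terms tend to $0$ by Proposition \ref{homog}, Lemma \ref{replace} (1) and Lemma \ref{ergodic} (2), respectively. This proves \eqref{goal}, and with it Theorem \ref{main0}.

\section{Proof of Theorem \ref{main1}}

\subsection{Frequency representation}

For $s\ne0$ with $\re s\ge0$ put $a_x:=s/(1+2\gamma\mu_xs)$. Consider the system
\begin{equation}\label{ladder}
g_x-g_{x-1}=sm_xv_x,\qquad v_{x+1}-v_x=a_xg_x-1_{\{x=0\}},\qquad x\in\Z .
\end{equation}
With $(\nabla g)_x:=g_x-g_{x-1}$, it is equivalent to $(s^{-1}\nabla^*m^{-1}\nabla+a)g=1_{\{0\}}$. The real part of this operator is bounded below by $\inf_x\re a_x\ge\inf_x2\gamma\mu_x|a_x|^2>0$. So \eqref{ladder} has a unique solution in $\ell^2$, which is continuous in $s$ and analytic for $\re s>0$. It satisfies
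\begin{equation}\label{g0}
\overline{g_0}=\sum_x\Big(a_x|g_x|^2+\frac{|g_x-g_{x-1}|^2}{sm_x}\Big).
\end{equation}
In particular $\re g_0>0$.

For $\re s>0$ let $(\hat r,\hat v):=(s-G)^{-1}\n_0$ and
\[
\tau_x:=\hat r_x+2\gamma\mu_x(\hat v_{x+1}-\hat v_x)-\sqrt{\mu_0}\,1_{\{x=0\}} .
\]
The resolvent equation reads $s\hat r_x=\hat v_{x+1}-\hat v_x$ and $sm_x\hat v_x=\tau_x-\tau_{x-1}$. Hence $(\tau,\hat v)=-\sqrt{\mu_0}\,a_0(g,v)$, and
\[
\langle\n_y,(s-G)^{-1}\n_0\rangle=-\sqrt{\mu_0\mu_y}\,a_0a_yg_y,\qquad y\ne0 .
\]

Unless stated otherwise, we now take $s=i\omega$ with $\omega>0$. We define
\[
d_y:=\re a_y=2\gamma\mu_y|a_y|^2=\frac{2\gamma\mu_y\omega^2}{1+4\gamma^2\mu_y^2\omega^2},
\]
\[
F_x(\omega):=\sum_{y\ge x}d_y|g_y|^2\quad(x\ge1),\qquad F^-(\omega):=\sum_{y\le-1}d_y|g_y|^2 .
\]
By \eqref{dissip}, $\sum_yK_{0y}\le1$. Plancherel's theorem gives
\begin{equation}\label{planch}
\Gamma(L):=\Gamma^+_0(L)=\frac{2\mu_0}\pi\int_0^\infty\frac{\omega^2F_L(\omega)}{1+4\gamma^2\mu_0^2\omega^2}d\omega .
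\end{equation}
The reflection
\begin{equation}\label{reflection}
(g_x,v_x,m_x)\mapsto(g_{-x},-v_{1-x},m_{1-x})
\end{equation}
preserves \eqref{ladder} and the law of the masses. It exchanges $F_1$ with $F^-$ and $\Gamma_0^+$ with $\Gamma_0^-$. So it is enough to prove the theorem for $\Gamma(L)$.

\subsection{Proof of (1)}

\begin{lemma}\label{decay}
There is $c>0$ such that $F_L(\omega)\lesssim e^{-cL\min(\omega,1)^2}F_1(\omega)$.
\end{lemma}

\begin{proof}
For $y\ge1$, \eqref{ladder} gives $\bar v_{y+1}g_y-\bar v_yg_{y-1}=\bar a_y|g_y|^2+i\omega m_y|v_y|^2$. Summing over $y\ge x\ge1$ we get
\begin{equation}\label{flux}
-\bar v_xg_{x-1}=\sum_{y\ge x}\big(\bar a_y|g_y|^2+i\omega m_y|v_y|^2\big),\qquad F_x=-\re(\bar v_xg_{x-1}).
\end{equation}
Let $x\ge2$, and put $U:=\sum_{y\ge x-1}|g_y|^2$ and $V:=\sum_{y\ge x}|v_y|^2$. We write $|v_x|^2$ and $|g_{x-1}|^2$ as telescoping sums and use \eqref{ladder} with $|a_y|\le\omega$:
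\[
|v_x|^2\le2\omega\sqrt{UV},\qquad|g_{x-1}|^2\le2\omega m_+\sqrt{UV}.
\]
The imaginary part of \eqref{flux} now gives $m_-V\le U+2\sqrt{m_+UV}$, and hence $V\lesssim U$. It follows that
\[
\sum_{y\ge x}F_y\le\sqrt{UV}\lesssim U\lesssim\min(\omega,1)^{-2}F_{x-1}.
\]
Since $F_y$ is nonincreasing in $y$, it is at least halved every $C\min(\omega,1)^{-2}$ steps.
\end{proof}

Let $p(k):=\frac2{\pi(1+k^2)}$, a probability density on $(0,\infty)$.

\begin{lemma}\label{sumrule}
The integral $\int_0^\infty p(k)(F_1+F^-)(k\delta)\,dk$ is $O(1)$ for $0<\delta\le1$. Almost surely, its upper limit as $\delta\to0$ is at most $\frac12$.
\end{lemma}

\begin{proof}
By \eqref{g0}, $\re g_0$ is a positive harmonic function on $\{\re s>0\}$, and its boundary values at $\pm i\omega$ dominate $(F_1+F^-)(\omega)$. A positive harmonic function dominates the Poisson integral of its boundary values. So the integral is at most the value of $g_0$ at the real point $s=\delta$.

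At this point, for every real $f\in\ell^2$,
\[
g_0=\sum_x\big\{g_x(1_{\{x=0\}}+f_{x+1}-f_x)+f_x(g_x-g_{x-1})\big\}.
\]
The Cauchy--Schwarz inequality and \eqref{g0} give
\[
g_0\le\sum_x(\delta^{-1}+2\gamma\mu_x)(1_{\{x=0\}}+f_{x+1}-f_x)^2+\delta\sum_xm_xf_x^2 .
\]
Take $f_x=\frac12e^{\delta x}$ for $x\le0$ and $f_x=-\frac12e^{-\delta(x-1)}$ for $x\ge1$. The term $x=0$ of the first sum vanishes, and both sums are $O(1)$. The first sum tends to $\frac14$. The second tends to $\frac14$ a.s., by the law of large numbers.
\end{proof}

From now on $\delta:=L^{-1/2}$. By Lemma \ref{decay}, the frequencies $\omega\ge1$ contribute $O(e^{-cL}\Gamma(1))=O(e^{-cL})$ to \eqref{planch}. For $k_0\ge0$, the two lemmas give
\begin{equation}\label{largek}
L^{3/2}\int_{k_0\delta\le\omega\le1}\omega^2F_L(\omega)\,d\omega\lesssim\sup_{k\ge k_0}k^2(1+k^2)e^{-ck^2}.
\end{equation}
The choice $k_0=0$ proves (1).

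\subsection{Moments of the reflection and transmission coefficients}

For $x\ge1$ introduce the amplitudes of the right-moving and left-moving waves,
\[
\alpha_x:=\tfrac12(g_{x-1}-v_x),\qquad\beta_x:=\tfrac12(g_{x-1}+v_x).
\]
By \eqref{flux}, $F_x=|\alpha_x|^2-|\beta_x|^2$. This identity holds for every $\ell^2$ solution of the equations \eqref{ladder} with indices $\ge x$. If $\alpha_x=0$, it forces $F_x=0$, and then the solution vanishes. So these half-line solutions form a space of dimension at most one.

Our solution is nontrivial on every half-line, because $g_0\ne0$ and the recursion \eqref{ladder} is invertible. Hence $\alpha_x\ne0$, and we can define
\[
R_x:=\frac{\beta_x}{\alpha_x},\qquad\rho_x:=|R_x|^2,\qquad\Theta^j_x:=\frac{F_{x+j}}{|\alpha_x|^2}\quad(j\ge0).
\]
They are functions of $(m_x,m_{x+1},\dots)$, and the functions do not depend on $x$. Moreover
\begin{equation}\label{monotone}
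0\le\Theta^{j+1}_x\le\Theta^j_x\le\Theta^0_x=1-\rho_x\le1 .
\end{equation}

We compute the effect of one step. Write $R=R_2$, $\rho=\rho_2$, $\Theta=\Theta^j_2$ and $\xi=m_1-1$. From \eqref{ladder},
\begin{align*}
Z:=\alpha_1/\alpha_2&=1+\tfrac12\big[i\omega m_1(1-R)+a_1(1+i\omega m_1)(1+R)\big],\\
\beta_1/\alpha_2&=R+\tfrac12\big[i\omega m_1(1-R)-a_1(1-i\omega m_1)(1+R)\big].
\end{align*}
By the definition of $F_x$,
\[
\Theta^{j+1}_1=|Z|^{-2}\Theta,\qquad1-\rho_1=|Z|^{-2}\big(1-\rho+d_1|1+R|^2\big).
\]
Since $a_1=i\omega+2\gamma\mu_1\omega^2+O(\omega^3)$,
\[
|Z|^2=1+\omega\xi\im R+\omega^2\Big[\big|1+\tfrac\xi2(1-R)\big|^2+(2\gamma\mu_1-m_1)(1+\re R)\Big]+O(\omega^3).
\]
The bracket equals $\frac{\xi^2}4(1+\rho)+2\gamma\mu_1$ plus a multiple of $\re R$. Using $(\im R)^2=\frac12(\rho-\re R^2)$, we obtain for small $\omega$
\begin{align}
R_1-R&=-2i\omega R+\tfrac i2\omega\xi(1-R)^2+O(\omega^2),\label{stepR}\\
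\Theta^{j+1}_1-\Theta&=-\omega\xi\Theta\im R-\omega^2\Theta\big[\tfrac{\xi^2}4(1-\rho)+2\gamma\mu_1+{\rm osc}\big]+O(\omega^3),\label{stepT}\\
\rho_1-\rho&=\omega\xi(1-\rho)\im R+\omega^2\big[\tfrac{\xi^2}4(1-\rho)^2-4\gamma\mu_1\rho+{\rm osc}\big]+O(\omega^3).\label{steprho}
\end{align}
Here ``osc'' denotes a linear combination of $\re R$, $\re R^2$, $\rho\re R$ and $\rho\re R^2$, whose coefficients are bounded functions of $(m_1,m_2)$.

Fix a nondegenerate compact interval $I\subset(0,\infty)$. We consider two frequencies $\omega=k\delta$ and $\omega'=k'\delta$ with $k,k'\in I$, and mark the quantities at $\omega'$ by a prime. Let
\[
\zeta^j_x:=(R_x,\Theta^j_x,R'_x,\Theta'^j_x),\qquad\langle\varphi\rangle_j:=\E\varphi(\zeta^j_1)=\E\varphi(\zeta^j_2).
\]
Put $w^0(y):=u$ and $w^1(y):=e^{-y\B}u^-$. By Lemma \ref{jacobi},
\begin{equation}\label{wode}
\partial_yw^\iota=-\B_\iota w^\iota,\qquad|w^\iota_n(y)|\le1 .
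\end{equation}
By a \emph{monomial} we mean a function $f(R,\Theta)=\Theta^\iota R^n\bar R^{\tilde n}$ with $\iota\in\{0,1\}$. Its \emph{charge} is $n-\tilde n$, and we set $\hat f(y):=1_{\{n=\tilde n\}}w^\iota_n(y)$.

\begin{proposition}\label{moments}
Let $f$ be a monomial and let $f'\in\{1,\bar f\}$. For large $L$, uniformly in $0\le j\le L$ and in $k,k'\in I$ with $|k-k'|\ge\delta^{1/6}$,
\[
\langle f\otimes f'\rangle_j=\hat f(k^2j/L)\,\widehat{f'}(k'^2j/L)+O(\delta^{1/6}).
\]
The constant depends on $f$ and $I$.
\end{proposition}

\begin{proof}
Let $M:=\lceil\delta^{-1/6}\rceil$. The vector $\zeta^j_x$ lies in the convex set $(\{|R|\le1\}\times[0,1])^2$. On this set, the derivatives of order $r\le3$ of a product of monomials of degree $O(M)$ are $O(M^r)$. The variable $\xi$ is centered and independent of $\zeta^j_2$.

\emph{Step 1: nonzero charge.} Let $\varphi$ be the tensor product of two monomials of degree $O(M)$, with charges $l$ and $l'$. Taylor's formula, \eqref{stepR} and \eqref{stepT} give
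\begin{equation}\label{first}
\langle\varphi\rangle_{j+1}-\langle\varphi\rangle_j=-2i\delta(lk+l'k')\langle\varphi\rangle_j+O(M^2\delta^2).
\end{equation}
On the other hand, \eqref{monotone} and \eqref{stepT} give
\[
\E|\Theta^j_1-\Theta^{j+1}_1|=\langle\Theta\rangle_j-\langle\Theta\rangle_{j+1}=O(\delta^2),
\]
and the same holds for $\Theta'$. Since $R_1$ and $R'_1$ do not depend on $j$, the left side of \eqref{first} is $O(\delta^2)$. Therefore
\begin{equation}\label{charged}
|lk+l'k'|\,|\langle\varphi\rangle_j|\lesssim M^2\delta .
\end{equation}
This proves the proposition when $f$ has nonzero charge.

\emph{Step 2: the recursion for zero charge.} Fix $\iota,\iota'\in\{0,1\}$ and put
\[
U_{n,n'}(j):=\langle\Theta^\iota\rho^n\Theta'^{\iota'}\rho'^{n'}\rangle_j,\qquad\mathsf B:=k^2\B_\iota\otimes1+k'^2\,1\otimes\B_{\iota'} .
\]
We claim that, at every index with $n+n'<M$,
\begin{equation}\label{recursion}
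U(j+1)=(1-\delta^2\mathsf B)U(j)+O(\delta^{2+1/6}).
\end{equation}

Expand to second order in $(\rho,\Theta,\rho',\Theta')$, using \eqref{stepT} and \eqref{steprho}. The remainder is $O(M^3\delta^3)$, and the terms of order $\delta$ have mean zero. There is a bounded number of terms of order $\delta^2$. Each is a function of $(m_1,m_2)$ of size $O(M^2\delta^2)$, multiplied by a product of monomials of degree $O(M)$ evaluated at $\zeta^j_2$.

The vector $\zeta^j_2$ is within $O(\delta)$ of $\zeta_3^{\max(j-1,0)}$, which is independent of $(m_1,m_2)$. So the expectation of each such term factorizes, with an error $O(M^3\delta^3)$.

The nonzero charges $(l,l')$ that occur are $(\pm1,0)$, $(\pm2,0)$, $(0,\pm1)$, $(0,\pm2)$ and $(\pm1,\pm1)$. For all of them $|lk+l'k'|\gtrsim\delta^{1/6}$. By \eqref{charged} their contribution is $O(M^4\delta^{3-1/6})=O(\delta^{2+1/6})$. This covers all mixed second derivatives in the two frequencies, since they carry the factor $\im R\,\im R'$.

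The terms of zero charge are those produced by $\delta^2(k^2\mathcal G+k'^2\mathcal G')$, where
\begin{align*}
\mathcal G:={}&[\kappa(1-\rho)^2-2\nu\rho]\partial_\rho-[\kappa(1-\rho)+\nu]\Theta\partial_\Theta\\
&+\kappa\rho\big[(1-\rho)^2\partial_\rho^2-2(1-\rho)\Theta\partial_\Theta\partial_\rho+\Theta^2\partial_\Theta^2\big].
\end{align*}
A direct computation gives
\[
-\mathcal G(\Theta^\iota\rho^n)=\Theta^\iota\big\{\kappa(n+\iota)^2(\rho^n-\rho^{n+1})+\kappa n^2(\rho^n-\rho^{n-1})+\nu(2n+\iota)\rho^n\big\}.
\]
Comparing with \eqref{defB}, we obtain \eqref{recursion}.

\emph{Step 3: the case $\iota=\iota'=0$.} Now $U$ does not depend on $j$. Let $E:=U-u\otimes u$. Then $E_{0,0}=0$ and $|E|\le1$. By \eqref{recursion} and $\B_0u=0$, we have $\mathsf BE=O(\delta^{1/6})$ for $n+n'<M$. Also
\[
\mathsf B(n+n')=2\nu(k^2n+k'^2n')(n+n')\gtrsim1\qquad\text{for }(n,n')\ne(0,0).
\]
For a large constant $C$ consider $E^\pm:=\pm E-C\delta^{1/6}(n+n')$. These functions are nonpositive at the origin and on $\{n+n'\ge M\}$, and $\mathsf BE^\pm\le0$ at all other indices. At a positive maximum of $E^\pm$, \eqref{defB} would give $\mathsf BE^\pm>0$. Hence $E^\pm\le0$, that is,
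\begin{equation}\label{stat}
|\E[\rho_1^n\rho_1'^{n'}]-u_nu_{n'}|\lesssim(n+n')\delta^{1/6}\qquad\text{for all }n,n' .
\end{equation}

\emph{Step 4: general $\iota,\iota'$.} Let $\bar U(j):=w^\iota(k^2j\delta^2)\otimes w^{\iota'}(k'^2j\delta^2)$. By \eqref{wode}, $\bar U$ satisfies \eqref{recursion} with the smaller error $O(M^4\delta^4)$. Put
\[
V_{n,n'}:=n+n'+2,\qquad\Delta_j:=\sup_{n,n'}\frac{|U_{n,n'}(j)-\bar U_{n,n'}(j)|}{V_{n,n'}} .
\]
Since $\Theta^0_1=1-\rho_1$, \eqref{stat} gives $\Delta_0\lesssim\delta^{1/6}$.

For large $L$, the rows of $1-\delta^2\mathsf B$ with $n+n'<M$ have nonnegative entries, because $M\delta\to0$. By \eqref{defB}, $(1-\delta^2\mathsf B)V\le(1+C\delta^2)V$. On $\{n+n'\ge M\}$ we use $|U-\bar U|\le2$. Thus
\[
\Delta_{j+1}\le\max\big\{2/M,\ (1+C\delta^2)\Delta_j+C\delta^{2+1/6}\big\}.
\]
It follows that $\Delta_j\lesssim\delta^{1/6}$ for $j\le L=\delta^{-2}$.
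\end{proof}

\subsection{Proof of (2)}

We have $F_L=|\alpha_1|^2\Theta^{L-1}_1$. The factor $|\alpha_1|^2$ is not uniformly bounded, so we first derive lower bounds from Proposition \ref{moments}. Lemma \ref{sumrule} will then turn them into limits.

Let $R^-$ be the image of $R_1$ under \eqref{reflection}. It is a function of $(m_0,m_{-1},\dots)$. Hence it is independent of $\zeta^j_1$, and as a function of $\omega$ it has the same law as $R_1$. The equation $v_0-v_1+a_0g_0=1$ gives
\[
\alpha_1=\frac{1+R^-}{2(1-R_1R^-)+a_0(1+R_1)(1+R^-)} .
\]
For $0<q<1$ and $|z|\le1$ we have
\[
|1-qz|^2-q|1-z|^2=(1-q)(1-q|z|^2)\ge(1-q)^2 .
\]
Since $|a_0|\le\omega$, it follows that for $12\omega\le(1-q)^2$
\[
|\alpha_1|^2\ge\mathcal P_q:=\frac{q\,|1+R^-|^2}{4\,|1-qR_1R^-|^2}.
\]
Consequently, for these $\omega$,
\begin{equation}\label{lower}
F_L\ge\mathcal P_q\Theta^{L-1}_1,\qquad F_1-F_L\ge\mathcal P_q(\Theta^0_1-\Theta^{L-1}_1).
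\end{equation}

Let $f,f^-$ be monomials, the second without the factor $\Theta$. Let $\chi$ be a bounded measurable function, and let $j\in\{0,L-1\}$. We expand the square below, use the independence of the two half-lines, and apply Proposition \ref{moments} outside the strip $|k-k'|<\delta^{1/6}$. The result is
\[
\E\Big|\int_I\chi(k)\big\{[f(R_1,\Theta^j_1)f^-(R^-)](k\delta)-\hat f(k^2j/L)\widehat{f^-}(0)\big\}dk\Big|^2\lesssim L^{-1/12}.
\]
By the Borel--Cantelli lemma, the integral tends to $0$ a.s.\ along the sequence $L=\ell^{13}$, $\ell\in\N$. Until the last paragraph of the proof we take limits along this sequence.

The expansion of $\mathcal P_q$ in powers of $R_1,R^-$ and their conjugates has absolutely summable coefficients. Only the terms in which both charges vanish survive in the limit. Hence, almost surely,
\[
\int_I\chi(k)[\mathcal P_q\Theta^{L-1}_1](k\delta)\,dk\longrightarrow\int_I\chi(k)\,\frac q4\sum_{n\ge0}q^{2n}u^+_nw^1_n(k^2)\,dk .
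\]
The same holds with $\Theta^0_1$ and $w^1_n(0)$ in place of $\Theta_1^{L-1}$ and $w^1_n(k^2)$. As $q\uparrow1$, the function $\frac q4\sum_nq^{2n}u_n^+w^1_n(y)$ converges uniformly in $y$ to
\[
\Psi(y):=\tfrac14\langle u^+,e^{-y\B}u^-\rangle,
\]
and $\Psi(0)=\frac14$ by Lemma \ref{jacobi}.

Now let $\chi\ge0$ be bounded and integrable. In the next formulas the integrals are over $k\in(0,\infty)$, the fluxes are evaluated at $k\delta$, and $\Psi$ is evaluated at $k^2$. We use \eqref{lower}, and let $q\uparrow1$ and $I\uparrow(0,\infty)$ along sequences. Almost surely,
\begin{equation}\label{liminf}
\liminf\int\chi F_L\ge\int\chi\Psi,\qquad\liminf\int\chi(F_1-F_L)\ge\int\chi(\tfrac14-\Psi).
\end{equation}
Adding these inequalities for $\chi=p$ and applying \eqref{reflection}, we also get $\liminf\int pF^-\ge\frac14$.

If $0\le\chi\le p$, we write
\[
\int\chi F_L=\int p(F_1+F^-)-\int(p-\chi)F_L-\int p(F_1-F_L)-\int pF^- .
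\]
Lemma \ref{sumrule} and the lower bounds give
\[
\limsup\int\chi F_L\le\frac12-\int(p-\chi)\Psi-\int p(\tfrac14-\Psi)-\frac14=\int\chi\Psi .
\]
Together with \eqref{liminf}, this shows that $\int\chi F_L\to\int\chi\Psi$ a.s.

We apply this to a small multiple of $k^21_{\{k\le k_0\}}$ for each $k_0\in\N$. By \eqref{planch} and \eqref{largek},
\[
L^{3/2}\Gamma(L)\longrightarrow\frac{2\mu_0}\pi\int_0^\infty k^2\Psi(k^2)\,dk=\frac{\mu_0}{8\sqrt\pi}\langle u^+,\B^{-3/2}u^-\rangle .
\]
Here we used $\int_0^\infty k^2e^{-\lambda k^2}dk=\frac{\sqrt\pi}4\lambda^{-3/2}$. Since $\B u^-=\nu u^+$, the limit equals $c_*\mu_0$.

Finally, $\Gamma$ is nonincreasing and $(\ell+1)^{13}/\ell^{13}\to1$. The convergence therefore holds along all integers $L$.

\section{Proof of Theorem \ref{main2}}

By the spectral theorem and Lemma \ref{jacobi}, the formula
\[
\int\varphi\,d\varsigma:=\nu^{-1}\langle\B^{1/2}u^-,\varphi(\B)\B^{1/2}u^-\rangle
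\]
defines a measure $\varsigma$ on $[\nu+\kappa/4,\infty)$ of total mass $\langle u^+,u^-\rangle=1$. It satisfies
\[
\sqrt8\,D=\nu\int\lambda^{-3/2}\varsigma(d\lambda),\qquad\int\lambda\,\varsigma(d\lambda)=\nu\|u^+\|^2\le\nu+\kappa .
\]
The upper bound on $D$ follows from the location of the support. The lower bound follows from Jensen's inequality. The remaining assertions follow from these bounds, since $\nu$ is proportional to $\gamma$, and $\nu=\gamma$ when $\sigma=0$.

\appendix

\section{Auxiliary Results}

\begin{lemma}\label{jacobi}
The sequence $u^-$ belongs to the domain of $\B$, and
\[
\B_0u=0,\qquad\B u^-=\nu u^+,\qquad\langle u^+,u^-\rangle=1,
\]
\[
\|u^-\|\le1,\qquad\|u^+\|^2\le1+\frac\kappa\nu,\qquad\B\ge\nu+\frac\kappa4 .
\]
\end{lemma}

\begin{proof}
Let $\rho(t):=\kappa t/(\kappa t+2\nu)$. Every power of $(1-\rho)^{-1}$ is integrable against $e^{-t}dt$, so $u_n$ decays faster than any power of $n$. The truncations of $u^-$ therefore converge in the graph norm, and $u^-$ lies in the domain.

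Since $\frac{d\rho}{dt}=\frac\kappa{2\nu}(1-\rho)^2$, an integration by parts gives
\[
2\nu nu_n=\kappa n^2(u^-_{n-1}-u^-_n),\qquad n\ge1 .
\]
This is the equation $\B_0u=0$. It also yields
\[
(\B_1u^-)_n=2\nu(n+1)u_{n+1}-2\nu nu_n+\nu(2n+1)(u_n-u_{n+1})=\nu u^+_n .
\]
The sums $\sum_nu^+_nu^-_n$ and $\sum_nu^-_n$ telescope to $1$, and $u^-_n\ge0$. By Jensen's inequality,
\[
\|u^+\|^2\le\int_0^\infty e^{-t}\sum_n(1+\rho)^2\rho^{2n}dt=\int_0^\infty e^{-t}\frac{1+\rho}{1-\rho}dt=1+\frac\kappa\nu .
\]

For a finitely supported real $f$ we have
\[
\langle f,\B_1f\rangle=\sum_n\big\{\kappa(n+1)^2(f_n-f_{n+1})^2+\nu(2n+1)f_n^2\big\}.
\]
The lower bound on $\B$ now follows from Hardy's inequality in the form
\[
\|f\|^2=\sum_n(n+1)(f_n^2-f_{n+1}^2)\le2\|f\|\Big(\sum_n(n+1)^2(f_n-f_{n+1})^2\Big)^{1/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{ergodic}
$(1)$ Let $Y$ be an integrable stationary field. Almost surely, for every continuous $g$ with $|g(y)|\lesssim(1+y^2)^{-1}$,
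\[
\lim_{\epsilon\to0}\epsilon\sum_xY_xg(\epsilon x)=\E[Y_0]\int_\R g\,dy .
\]
$(2)$ If integrable stationary fields $Y^\epsilon\ge0$ decrease to $0$ a.s.\ as $\epsilon\downarrow0$, then $\epsilon\sum_xY^\epsilon_x(1+\epsilon^2x^2)^{-1}\to0$ a.s.
\end{lemma}

\begin{proof}
Birkhoff's theorem gives the limit in (1) for compactly supported step functions. It also gives $\sup_nn^{-1}\sum_{|x|\le n}|Y_x|<\infty$ a.s. This bound controls the error of a uniform approximation of $g$ on $[-\ell,\ell]$. Summed over dyadic intervals, it shows that the contribution of $|\epsilon x|>\ell$ tends to $0$ as $\ell\to\infty$, uniformly in $\epsilon$.

For (2), bound $Y^\epsilon$ by $Y^{1/n}$ for $\epsilon\le1/n$, apply (1), and let $n\to\infty$.
\end{proof}

\end{document}
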